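# Bose–Einstein condensation forces infinite cycles for interacting bosons with spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ interacting Brownian bridges in a torus of volume $N/\rho$, with terminal points attached to initial points by a permutation that receives a weight $q$ per cycle. For integer $q$ this is the Gibbs state of a Bose gas with $q$ spin states. Let $q\ge2$, and let the pair potential be bounded, superstable and of integrable decay. We prove, at every temperature and density, that off-diagonal long-range order implies a positive density of particles in infinite cycles. If the condensate lies in the zero-momentum mode, there are macroscopic cycles. If moreover its density does not fluctuate, their normalised lengths follow the Poisson–Dirichlet law with parameter $q$. As a consequence, every such condensed gas is a ferromagnet. No parameter is assumed small. The spinless case $q=1$ is not covered.

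## 1. Introduction and main results

### 1.1 Introduction

This article concerns the cycles of the permutation $\sigma\in\mathfrak S_N$ under the probability measure

$$
\mathbb P_N(\sigma,d\omega)=\frac{q^{\operatorname{cyc}\sigma}}{N!\,Z_N}\int_{\Lambda^N}dX\,\bigotimes_{i=1}^N\mu^\beta_{x_i,x_{\sigma(i)}}(d\omega_i)\,\exp\Big\{-\sum_{i<j}\int_0^\beta v_\Lambda(\omega_i(t)-\omega_j(t))\,dt\Big\}.\tag{1.1}
$$

Here $\Lambda$ is the $d$-dimensional cubic torus of volume $N/\rho$, and $\mu^\beta_{x,y}$ is the non-normalised Brownian bridge measure on $\Lambda$ with generator $\Delta$. The function $v_\Lambda$ is the periodisation of a pair potential $v$, and $\operatorname{cyc}\sigma$ is the number of cycles of $\sigma$. For $q\in\mathbb N$, the constant $Z_N$ is the partition function at temperature $1/\beta$ of $N$ bosons with $q$ spin states and spin-independent forces.

Feynman [F53] proposed that the superfluid transition is marked by the appearance of long cycles. Penrose and Onsager [PO56] introduced the criterion now used to define Bose–Einstein condensation, off-diagonal long-range order (ODLRO). The two notions concern different path ensembles. ODLRO says that an *open* path with distant end points has non-vanishing weight, whereas (1.1) contains only *closed* loops. Closing the open path by hand has a cost that grows with the distance between its ends, so neither notion evidently implies the other.

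We prove that ODLRO implies infinite cycles for every $q\ge2$ (Theorem 1.1). We also determine the law of the longest cycles from the condensate alone (Theorem 1.2).

Let us describe earlier work. Adams and König [AK08] found the large deviations of symmetrised bridges in a fixed box and interpreted their rate function through long cycles. For the interacting gas in the thermodynamic limit, this programme led to variational formulas for the free energy [ACK11], [Kö26]. The latter paper describes the relation between condensation and long loops as unsettled.

For the ideal gas the two notions are equivalent [S93], [S02], and the long cycles are Poisson–Dirichlet distributed [BU11]. Mean-field gases are treated in [BCMP05], [DMP05]. Ueltschi [U06] conjectured a formula for the interacting gas under which ODLRO implies infinite cycles, and argued that the converse fails in crystals. The preprint [S21] asserts the equivalence for spinless bosons with potentials of positive type. We use nothing from it, and our potentials need not be of positive type. Condensation of dilute spinless hard spheres is the subject of the recent preprint [O26].

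The relation between cycles and spin correlations goes back to [T93], [S93]. Eisenberg and Lieb [EL02] showed that bosons with spin-independent forces have fully polarised ground states. That condensation brings about a spontaneous magnetisation was predicted for hydrogen in [SR80]. The Poisson–Dirichlet law was conjectured for lattice loop models in [GUW11]. Klippel [Kl26] proved it for the interchange process at large times. Section 4 borrows two ideas from that paper: hiding a local modification by averaging over its position, and reconnecting many short arcs by a random permutation.

The results are stated in Section 1.2 and discussed in Sections 1.3 and 1.4. Section 2 establishes our main tool, a Harnack inequality. Sections 3 and 4 contain the proofs of the theorems, and the Appendix recalls two facts from probability.

### 1.2 Condensation and long cycles

Fix $\beta,\rho\in(0,\infty)$ and an integer $q\ge2$. We call the spin states $\alpha\in[q]=\{1,\dots,q\}$ *colours*. The following is assumed throughout.

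**Assumption (V).** The function $v:\mathbb R^d\to\mathbb R$ is even and measurable, and $|v(x)|\le\psi(|x|)$ for a bounded non-increasing $\psi$ with $\int\psi(|x|)\,dx<\infty$. Furthermore $v$ is superstable: there are $v_0,b_0>0$ such that, for all $n$ and $x_1,\dots,x_n\in\mathbb R^d$,

$$
\sum_{i<j}v(x_i-x_j)\ge v_0\,\#\{i<j:|x_i-x_j|\le v_0\}-b_0n.\tag{1.2}
$$

Attractive tails are allowed.

Let $H_N=-\sum_i\Delta_i+\sum_{i<j}v_\Lambda(x_i-x_j)$ act on $L^2(\Lambda\times[q])^{\otimes N}$, and let $\Pi_+$ be the projection on symmetric functions. The Gibbs state is $\langle O\rangle=Z_N^{-1}\operatorname{Tr}(O\,\Pi_+e^{-\beta H_N})$. Write $\widehat N_p$ for the number of particles of momentum $p$, and put

$$
\nu_N=\frac1{|\Lambda|}\sum_p\langle\widehat N_p\rangle\,\delta_p,\qquad \varrho_N(n)=\frac n{|\Lambda|}\,\mathbb E_N[\#\{\text{cycles of length }n\}].
$$

We let $N\to\infty$ along any sequence on which $\nu_N\to\nu$ vaguely and $\varrho_N(n)\to\varrho(n)$ for all $n$. Every sequence has such a subsequence. The two order parameters are

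$$
\rho_0=\nu(\{0\}),\qquad \rho_\infty=\rho-\sum_{n\ge1}\varrho(n).
$$

The number $\rho_0$ is the mean value at infinity of the limiting one-particle density matrix, so $\rho_0>0$ is ODLRO. Since $\rho_0\ge\limsup_N\langle\widehat N_0\rangle/|\Lambda|$, it holds whenever the zero mode is macroscopically occupied. The number $\rho_\infty$ is the density of particles in infinite cycles, as in [S93], [U06].

For a cycle $\gamma$ and a set $Q$, let $|\gamma\cap Q|=\#\{i\in\gamma:x_i\in Q\}$.

**Theorem 1.1 (ODLRO implies infinite cycles).** *If $\rho_0>0$, then $\rho_\infty>0$. Moreover, there is $c>0$ such that, for every sufficiently large cube $Q$,*

$$
\liminf_{N\to\infty}\mathbb E_N\Big[\sum_\gamma|\gamma\cap Q|^2\Big]\ge c|Q|^2.\tag{1.3}
$$

Let $\boldsymbol\ell^N$ be the sequence of cycle lengths divided by $|\Lambda|$, in decreasing order. It lies in the set $\mathcal S$ of non-increasing non-negative sequences with sum at most $\rho$, which is compact in the norm $\|\cdot\|_2$. The Poisson–Dirichlet law $\mathrm{PD}(q)$ is recalled in the Appendix.

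**Theorem 1.2 (Macroscopic cycles).** *Assume $\rho_0>0$.*

*(i) If $\langle\widehat N_0\rangle/|\Lambda|\to\rho_0$, then $\liminf_N\mathbb E_N\|\boldsymbol\ell^N\|_2^2>0$.*

*(ii) Assume that*

$$
\big\langle(\widehat N_0/|\Lambda|-\rho_0)^2\big\rangle\to0.\tag{1.4}
$$

*Then every limit in distribution of $\boldsymbol\ell^N$ in $\mathcal S$ has the form $m\,\mathfrak p$, where $\mathfrak p$ has law $\mathrm{PD}(q)$, the random variable $m$ is independent of $\mathfrak p$, and $0<m\le\rho$ almost surely.*

### 1.3 Remarks

The hypothesis in (i) says that the whole condensate sits in the zero mode. Condition (1.4) says in addition that its density does not fluctuate. This is the behaviour expected in a pure condensed phase. Under (1.4), the ratios of the longest cycle lengths converge along the whole sequence, and their limit law depends only on $q$.

The theorems take condensation as their hypothesis and do not say when it occurs. Hard cores are excluded by (V). We also do not prove that $m=\rho_\infty$, that is, we do not rule out a positive density of particles in cycles of intermediate length.

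The assumption $q\ge2$ enters through identity (3.2), which degenerates at $q=1$. Our argument does not settle the spinless case.

### 1.4 Relation to magnetism

In the Gibbs state, positions and colours are jointly distributed as follows: sample (1.1) and colour the cycles independently and uniformly (see (2.1)). Let $N^{\alpha}_Q$ be the number of particles of colour $\alpha$ in $Q$.

**Corollary 1.3 (A condensate is a ferromagnet).** *If $\rho_0>0$, then $\liminf_N\langle(N^1_Q-N^2_Q)^2\rangle\ge\frac{2c}q|Q|^2$ for all large cubes $Q$. Furthermore, for all $t>0$,*

$$
\liminf_{N\to\infty}\frac1{|\Lambda|}\log\big\langle e^{t(N^1_\Lambda-N/q)}\big\rangle\ge\Big(1-\frac1q\Big)\rho_\infty\,t>0 .
$$

Thus the gas has ferromagnetic long-range order and a spontaneous magnetisation wherever it is condensed.

**Proof.** The first claim is (1.3), because $\langle(N^1_Q-N^2_Q)^2\rangle=\frac2q\mathbb E_N\sum_\gamma|\gamma\cap Q|^2$. For the second, Jensen's inequality gives

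$$
\log\langle e^{tN^1_\Lambda}\rangle\ge\mathbb E_N\sum_\gamma\log\frac{e^{t|\gamma|}+q-1}q .
$$

Bound the summand below by $t|\gamma|/q$ if $|\gamma|\le n$, and by $t|\gamma|-\log q$ otherwise. At most $N/n$ cycles are of the second kind. Let $N\to\infty$ and then $n\to\infty$. ∎

## 2. A Harnack inequality for the Gibbs state

### 2.1 The square root of the state

Let $\mathcal K_t(X,Y)$ be the kernel of $e^{-tH_N}$ on $L^2(\Lambda^N)$, and write $X_\sigma=(x_{\sigma(i)})_i$. If $O$ acts on positions and $O'$ on colours, then

$$
\langle O\otimes O'\rangle=\frac1{N!\,Z_N}\sum_\sigma\int(O\mathcal K_\beta)(X,X_\sigma)\,dX\sum_{\boldsymbol\alpha\in[q]^N}O'(\boldsymbol\alpha,\boldsymbol\alpha_\sigma).\tag{2.1}
$$

Let $E_i=|1\rangle\langle2|$ act on the colour of particle $i$. For $O'=E_j^*E_i$, the colour sum in (2.1) equals $q^{\operatorname{cyc}\sigma-1}$ if $i$ and $j$ lie in the same cycle, and vanishes otherwise.

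Let $\mathfrak m_{X,Y}$ be the product of the measures $\mu^{\beta/2}_{x_i,y_i}$, weighted by the interaction on $[0,\beta/2]$. Its mass is $\mathcal K_{\beta/2}(X,Y)$. For an event $G$ concerning the unlabelled paths on $[0,\beta/2]$, put

$$
W^G(X,\boldsymbol\alpha;Y,\boldsymbol\alpha')=\frac1{N!\sqrt{Z_N}}\sum_{\pi\in\mathfrak S_N}\mathbf 1\{\boldsymbol\alpha=\boldsymbol\alpha'_\pi\}\,\mathfrak m_{X,Y_\pi}(G).
$$

For the sure event we write $W$. This is the kernel of $Z_N^{-1/2}\Pi_+e^{-\beta H_N/2}$.

We regard these kernels as $L^2$ vectors, with scalar product $(\cdot,\cdot)$. Operators act on the first argument $\eta=(X,\boldsymbol\alpha)$, in which the kernels are symmetric, and we suppress the second. Inequalities between vectors are pointwise. By the Feynman–Kac formula,

$$
\langle O\rangle=(W,OW),\qquad0\le W^G\le W,\qquad\|W^G\|^2\le(W,W^G)=\mathbb P_N(G).\tag{2.2}
$$

We call a kernel *invariant* if, as an operator, it commutes with the colour action of $U(q)$. Every $W^G$ is invariant.

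Let $B=[0,R)^d$ with $R\ge1$, and let $B_z=z+B\subset\Lambda$. We write $\operatorname{av}_Q$ for the average over $z\in Q$, and $\operatorname{av}=\operatorname{av}_\Lambda$. Let $\mathcal N_z$ be the number of particles in $B_z$. Given $M\ge1$, put $\chi_z=\mathbf 1\{\mathcal N_z\le M|B|\}$.

The annihilation operators act on $n$-particle functions by $(a_\alpha(f)F)(\eta)=\sqrt n\int f(y)F(\eta,(y,\alpha))\,dy$. Define

$$
A_{z,\alpha}=\frac{a_\alpha(\mathbf 1_{B_z})}{|B|},\qquad\Phi_\alpha=\operatorname{av}A_{z,\alpha},\qquad s_z=\frac1{|B|}\sum_{i:\,x_i\in B_z}E_i,\qquad s=\operatorname{av}s_z=\frac1{|\Lambda|}\sum_iE_i .
$$

These operators and their adjoints preserve pointwise positivity. On functions of at most $N$ particles, $\|\Phi_\alpha\|^2\le\rho$, $\|s\|\le\rho$ and $\|\chi_zs_z\|\le M$.

The number of particles in the constant orbital of $B_z$ is $n_z=|B|\sum_\alpha A_{z,\alpha}^*A_{z,\alpha}$. It commutes with $\mathcal N_z$ and is at most $\mathcal N_z$.

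Put $t_Q(p)=|\operatorname{av}_Qe^{ip\cdot z}|^2$ and $\delta(R)=\int_{p\ne0}t_B\,d\nu$. By dominated convergence, $\delta(R)\to0$ as $R\to\infty$. Since $t_B$ is continuous and vanishes at infinity, translation invariance gives

$$
\langle n_z\rangle/|B|=\int t_B\,d\nu_N\to\rho_0+\delta(R).\tag{2.3}
$$

We also use the operator

$$
D=\sum_\alpha\operatorname{av}\,(A_{z,\alpha}-\Phi_\alpha)^*(A_{z,\alpha}-\Phi_\alpha)=\frac1{|\Lambda|}\sum_{p\ne0}t_B(p)\widehat N_p .
$$

Under either hypothesis of Theorem 1.2, $\langle D\rangle\to\delta(R)$.

### 2.2 A priori bounds

Let $\operatorname{osc}\omega_i=\sup_t\operatorname{dist}(\omega_i(t),\omega_i(0))$.

**Lemma 2.1.** *There is $C_0$, independent of $R$, such that for all large $N$*

$$
\langle\mathcal N_z^2\rangle\le C_0|B|^2\qquad\text{and}\qquad\mathbb E_N\sum_i\operatorname{osc}\omega_i\le C_0N .
$$

**Proof.** Apply (1.2) to many periodic copies of a configuration in $\Lambda$. This shows that (1.2) holds for $v_\Lambda$ and the torus distance, with $b_0+1$ in place of $b_0$, once $N$ is large. Let $\mathcal P(X)$ be the number of pairs within distance $v_0$, and put

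$$
F=\sum_i\operatorname{osc}\omega_i+v_0\int_0^\beta\mathcal P(\omega(t))\,dt .
$$

The function $g(x-y)=\int e^{\operatorname{osc}}\,d\mu^\beta_{x,y}$ is dominated by the periodisation of $Ce^{|x-y|-|x-y|^2/4\beta}$. So its supremum and its integral are at most a constant $C_1$, and integrating $g$ around a cycle of length $n$ gives at most $|\Lambda|C_1^n$. Since $\frac1{N!}\sum_\sigma\theta^{\operatorname{cyc}\sigma}\le2^{\theta+N}$ for $\theta>0$, we obtain

$$
Z_N\,\mathbb E_Ne^F\le e^{\beta(b_0+1)N}C_1^N\,2^{q|\Lambda|+N}.
$$

Keeping only $\sigma=\mathrm{id}$ and using Jensen's inequality,

$$
Z_N\ge\frac{(|\Lambda|(4\pi\beta)^{-d/2})^N}{N!}\,e^{-\beta\rho\|v\|_1N/2}\ge e^{-CN}.
$$

Therefore $\mathbb E_NF\le\log\mathbb E_Ne^F\le CN$, which gives the second bound.

By cyclicity of the trace, the law of $\mathcal P(\omega(t))$ does not depend on $t$. Hence $\mathbb E_N\mathcal P(X)\le CN$. By translation invariance, the number of particles in a cube of diameter $v_0$ has a bounded second moment. Cover $B_z$ by $C|B|$ such cubes and use Minkowski's inequality. ∎

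### 2.3 Moving particles inside a box

**Proposition 2.2 (Harnack inequality).** *Given $k\in\mathbb N$, $R\ge1$ and $\varepsilon>0$, there is $K<\infty$ with the following property. For all large $N$ and all $z$ we have $W=W_z^{\rm g}+W_z^{\rm b}$, with both terms non-negative and invariant, such that*

$$
\|W_z^{\rm b}\|^2\le(W,W_z^{\rm b})\le\varepsilon^2\qquad\text{and}\qquad W_z^{\rm g}(\eta)\le K\,W(\eta')
$$

*whenever $\eta'$ arises from $\eta$ by moving at most $k$ particles within $B_z$, keeping their colours.*

**Proof.** Let $r>\operatorname{diam}B$, and let $\psi_r$ be the periodisation of $y\mapsto\psi((|y|-r-1)_+)$. For a set $I$ of labels put

$$
h_z^I(\omega)=\sum_{j\notin I}\int_0^{\beta/2}\psi_r(\omega_j(t)-z)\,dt .
$$

Call a path on $[0,\beta/2]$ *confined* if it stays within distance $r+1$ of $z$. Then $h_z^I$ bounds the absolute value of the interaction of a confined path with the paths outside $I$.

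Let $G_z$ be the event that $h_z^\varnothing\le h$ and that all paths starting in $B_z$ stay within distance $r$ of $z$ until time $\beta/2$. By Lemma 2.1 and translation invariance,

$$
\mathbb P_N(G_z^{\rm c})\le\frac{C_0\rho|B|}{r-\operatorname{diam}B}+\frac{\beta\rho}{2h}\int_{\mathbb R^d}\psi((|y|-r-1)_+)\,dy .
$$

Choose $r$ and then $h$ so that this is at most $\varepsilon^2$. Put $W_z^{\rm g}=W^{G_z}$ and $W_z^{\rm b}=W^{G_z^{\rm c}}$. The first claim follows from (2.2).

For $|I|\le k$, let $G_z^I$ be the event that $h^I_z\le h$ and that the paths $\omega_i$, $i\in I$, start in $B_z$, are confined, and end within distance $r$ of $z$. Let $\zeta^I_z(u)$ be the integral, over confined bridges from $u\in B_z^I$ to the end points $y_I$, of the Boltzmann factor of all interactions that involve these bridges. The other paths are held fixed.

When the end points are within distance $r$ of $z$, the mass of the confined bridges lies between two positive constants. When $h^I_z\le h$, their energy is at most $kh+k^2\beta\|v_\Lambda\|_\infty$ in absolute value. So there is $K$, independent of $N$ and $z$, with

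$$
K^{-1/2}\le\zeta_z^I(u)\le K^{1/2}\qquad\text{for all }u\in B_z^I,\text{ on }G_z^I.\tag{2.4}
$$

Let $X^{I\to u}$ denote $X$ with $x_I$ replaced by $u$. For $x_I,u\in B_z^I$, integrating first over the paths in $I$ gives

$$
\mathfrak m_{X,Y}(G_z)\le\mathfrak m_{X,Y}(G^I_z)\le K\,\mathfrak m_{X^{I\to u},Y}(G_z^I)\le K\,\mathcal K_{\beta/2}(X^{I\to u},Y).
$$

Insert this in the definition of $W^{G_z}$. ∎

## 3. Proof of Theorems 1.1 and 1.2(i)

### 3.1 Outline of the proof

The operator

$$
O_z=\chi_zA_{z,1}^*A_{z,2},\qquad\|O_z\|\le M,
$$

changes the colour of a particle in the constant orbital of $B_z$. Under ODLRO, the condensates in distant boxes are nearly equal. An identity for two boxes converts this into long-range order of $O_z$ (Lemma 3.1).

In terms of paths, this gives two open paths that run in opposite directions between the boxes. The gaps between their ends have size at most $\operatorname{diam}B$, however far apart the boxes are. The Harnack inequality closes the gaps at bounded cost (Lemma 3.2). The result is a cycle through both boxes.

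### 3.2 Long-range order of the condensate spin

**Lemma 3.1.** *Let $\rho_0>0$ and $c_0=\rho_0^2/(8q(q+1))$. There are $M$ and $R$ such that*

$$
\liminf_{N\to\infty}\|\operatorname{av}_QO_zW\|^2\ge c_0
$$

*for every sufficiently large cube $Q$. Under the hypothesis of Theorem 1.2(i), this also holds for $Q=\Lambda$.*

**Proof.** Suppose first that $B_z\cap B_{z'}=\varnothing$. The operators $b_\alpha=|B|^{1/2}A_{z,\alpha}$ and $b'_\alpha=|B|^{1/2}A_{z',\alpha}$ satisfy the canonical commutation relations. Put $S_{\alpha\alpha'}=b_\alpha^*b_{\alpha'}$, and define $S'_{\alpha\alpha'}$ likewise. Let

$$
n=n_z+n_{z'},\qquad n_-=\tfrac12\sum_\alpha(b_\alpha-b'_\alpha)^*(b_\alpha-b'_\alpha),\qquad\chi=\mathbf 1\{\mathcal N_z+\mathcal N_{z'}\le M|B|\}.
$$

The projection $\chi$ commutes with every number-conserving polynomial in these operators. Since $\chi\le\chi_z\chi_{z'}$ and all kernels are non-negative,

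$$
|B|^2\,(O_{z'}W,O_zW)\ge\langle\chi S_{12}S'_{21}\rangle.\tag{3.1}
$$

By $U(q)$-invariance there are numbers $x,y$ with

$$
\langle\chi S_{\alpha_1\alpha_2}S'_{\alpha_3\alpha_4}\rangle=x\,\delta_{\alpha_1\alpha_2}\delta_{\alpha_3\alpha_4}+y\,\delta_{\alpha_1\alpha_4}\delta_{\alpha_2\alpha_3}.
$$

Put $T=\sum_{\alpha,\alpha'}S_{\alpha\alpha'}S'_{\alpha'\alpha}$. Contracting indices in the two possible ways gives $\langle\chi n_zn_{z'}\rangle=q^2x+qy$ and $\langle\chi T\rangle=qx+q^2y$. Hence

$$
q(q^2-1)\,\langle\chi S_{12}S'_{21}\rangle=\langle\chi(qT-n_zn_{z'})\rangle.\tag{3.2}
$$

Define self-adjoint $J_1,J_2,J_3$ by $J_1+iJ_2=\sum_\alpha b_\alpha^*b'_\alpha$ and $J_3=(n_z-n_{z'})/2$. The commutation relations give

$$
T=J_1^2+J_2^2-\frac n2,\qquad n_zn_{z'}=\frac{n^2}4-J_3^2,\qquad J_1=\frac n2-n_- .
$$

As $n$ and $n_-$ commute, we have the operator inequality

$$
qT-n_zn_{z'}\ge\frac{q-1}4\,n^2-qn\Big(n_-+\frac12\Big).
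$$

Fix $M\ge\max\{1,8C_0/\rho_0\}$. By Lemma 2.1,

$$
\langle(1-\chi)n\rangle\le4C_0|B|/M\le\rho_0|B|/2 .
$$

With (2.3), this gives $\langle\chi n^2\rangle\ge\langle\chi n\rangle^2\ge\rho_0^2|B|^2$ for large $N$. Since $\chi n\le M|B|$, (3.1) and (3.2) yield

$$
(O_{z'}W,O_zW)\ge2c_0-\frac M{q^2-1}\cdot\frac{\langle n_-\rangle+1/2}{|B|}.\tag{3.3}
$$

The definition of $n_-$ makes sense for all $z,z'$. The average of $\langle n_-\rangle/|B|$ over $z,z'\in Q$ equals $\int t_B(1-t_Q)\,d\nu_N$. For fixed $Q$ its limit is at most $\delta(R)$, because $t_Q(0)=1$. For $Q=\Lambda$ it equals $\langle D\rangle$, which tends to $\delta(R)$ under the stated hypothesis.

Choose $R$ so that $M(\delta(R)+|B|^{-1})\le c_0/2$. For large $Q$, at least three quarters of the pairs $(z,z')$ have disjoint boxes, and the other pairs contribute non-negative terms. Averaging (3.3) gives the lower bound $\frac34\cdot2c_0-c_0/2=c_0$. ∎

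### 3.3 Closing the gaps

**Lemma 3.2.** *Given $M,R,\varepsilon$, there is $K$ such that, for all large $N$ and all $z$,*

$$
0\le O_zW\le K\chi_zs_zW+F_z,\qquad\text{where }\|F_z\|\le M\varepsilon .
$$

**Proof.** Let $\eta\setminus i$ denote $\eta$ without particle $i$. Then

$$
(O_zF)(\eta)=\frac{\chi_z(\eta)}{|B|^2}\sum_{i:\,x_i\in B_z,\ \alpha_i=1}\int_{B_z}F(\eta\setminus i,(y,2))\,dy .
$$

Use Proposition 2.2 with $k=1$ to move $y$ to $x_i$. This gives $O_zW_z^{\rm g}\le K\chi_zs_zW$. Take $F_z=O_zW_z^{\rm b}$. ∎

**Proof of Theorems 1.1 and 1.2(i).** Take $M,R$ from Lemma 3.1 and $\varepsilon=\sqrt{c_0}/(2M)$. By Lemma 3.2,

$$
\liminf_{N\to\infty}\|\operatorname{av}_Q\chi_zs_zW\|^2\ge c_1:=\frac{c_0}{4K^2},
$$

and $c_1$ does not depend on $Q$.

Write $\operatorname{av}_Q\chi_zs_z=\sum_if_i(X)E_i$, where $f_i=|B|^{-1}\operatorname{av}_Q\chi_z\mathbf 1\{x_i\in B_z\}$. Put $f(\gamma)=\sum_{i\in\gamma}f_i$. By (2.1), the last display says that

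$$
\liminf_{N\to\infty}\mathbb E_N\sum_\gamma f(\gamma)^2\ge qc_1.\tag{3.4}
$$

We have $f_i\le\mathbf 1\{x_i\in Q+B\}/|Q|$. So (3.4) gives (1.3) for the cube $Q+B$. With $Q=\Lambda$ it gives Theorem 1.2(i).

We also have $\sum_if_i\le M$. Hence cycles of length at most $n$ contribute at most $Mn/|Q|$ to (3.4). By translation invariance, the longer cycles contribute at most

$$
M\,\mathbb E_N\sum_{|\gamma|>n}f(\gamma)\le M\Big(\rho-\sum_{j\le n}\varrho_N(j)\Big).
$$

Let $N\to\infty$, then $Q\uparrow\mathbb R^d$, then $n\to\infty$. This yields $\rho_\infty\ge qc_1/M>0$. ∎

## 4. Proof of Theorem 1.2(ii)

### 4.1 Outline of the proof

We assume (1.4) throughout this section. First we show that the total spin is aligned with the spin of the condensate (Proposition 4.1). Then we mark $k$ condensed particles in one box. They cut their cycles into $k$ arcs, and these are joined by an exactly Ewens-distributed permutation. The alignment implies that, for large $k$, all arcs and all unmarked cycles are short compared with $|\Lambda|$ (Lemma 4.3). Finally, marking hardly changes the law of $\sigma$ (Lemma 4.4).

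Write $(n)_k=n(n-1)\cdots(n-k+1)$ and $\lambda_k=\binom{k+q-1}k^{-1}$. The average of $(|e\rangle\langle e|)^{\otimes k}$ over unit vectors $e\in\mathbb C^q$ is $\lambda_k$ times the projection on symmetric tensors. Hence, for a normalised orbital $f$ with occupation number $n_f$, and for invariant $F,F'$,

$$
(a_1(f)^kF,\,a_1(f)^kF')=\lambda_k\,(F,(n_f)_kF').\tag{4.1}
$$

By (1.4) and the bound $\widehat N_0\le N$, we have $\||\Lambda|^{-k}(\widehat N_0)_kW-\rho_0^kW\|\to0$. So, uniformly over invariant $F$ of bounded norm,

$$
(\Phi_1^kW,\Phi_1^kF)=\lambda_k\rho_0^k\,(W,F)+o(1),\qquad N\to\infty.\tag{4.2}
$$

### 4.2 The total spin follows the condensate

In the vector $\Phi_1^kW$ with $k$ large, the condensate has essentially colour 1. We show that the transverse spin is then small.

**Proposition 4.1.** *The numbers $\epsilon_k=\limsup_N\|s\Phi_1^kW\|^2/(\lambda_k\rho_0^k)$ tend to zero as $k\to\infty$.*

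**Proof.** Fix $M,R,\varepsilon$, and apply Proposition 2.2 for two particles. The constant $K$ does not depend on the exponent $k$. With $\Psi=\Phi_1^kW$, write $s\Phi_1\Psi=T_1+T_2+T_3+T_4$, where

$$
\begin{aligned}
T_1&=\operatorname{av}\,(1-\chi_z)s_z\Phi_1\Psi,&T_2&=\operatorname{av}\chi_zs_z(\Phi_1-A_{z,1})\Psi,\\
T_3&=\operatorname{av}\chi_zs_zA_{z,1}\Phi_1^kW_z^{\rm b},\qquad&T_4&=\operatorname{av}\chi_zs_zA_{z,1}\Phi_1^kW_z^{\rm g}.
\end{aligned}
$$

Put $\tau_j=\limsup_N\|T_j\|^2/(\lambda_k\rho_0^k)$.

*First term.* Let $\Gamma=\operatorname{av}(1-\chi_z)\mathcal N_z/|B|$, so that $\Gamma\le\rho$. For fixed positions, $\operatorname{av}(1-\chi_z)s_z$ has norm at most $\Gamma$. Since $\Gamma$ increases when particles are added,

$$
\|T_1\|^2\le\rho\,(\Phi_1^{k+1}W,\Gamma\Phi_1^{k+1}W)\le\rho\,(\Phi_1^{k+1}W,\Phi_1^{k+1}\Gamma W).
$$

Lemma 2.1 gives $\langle\Gamma\rangle\le C_0/M$. By (4.2), $\tau_1\le\rho\rho_0C_0/M$.

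*Second term.* The operator $D$ commutes with $\Phi_1$, so $\|T_2\|^2\le M^2(\Phi_1^kW,\Phi_1^kDW)$. Thus $\tau_2\le M^2\delta(R)$.

*Third term.* We have $\|\chi_zs_zA_{z,1}\|^2\le M^2(M+1)$. By positivity, $\|\Phi_1^kW_z^{\rm b}\|^2\le(\Phi_1^kW,\Phi_1^kW_z^{\rm b})$. Thus $\tau_3\le M^2(M+1)\varepsilon^2$.

*Fourth term.* With $F=\Phi_1^kW_z^{\rm g}$,

$$
(\chi_zs_zA_{z,1}F)(\eta)=\frac{\chi_z(\eta)\sqrt{N-k}}{|B|^2}\sum_{i:\,x_i\in B_z,\ \alpha_i=1}\int_{B_z}F(\eta\setminus i,(x_i,2),(y,1))\,dy .
$$

Exchange the positions of the two displayed particles. By Proposition 2.2, integrated over the $k$ particles removed by $\Phi_1^k$, the integrand is at most $K\Psi(\eta,(y,2))$. The sum has at most $M|B|$ terms, so $\chi_zs_zA_{z,1}F\le KMA_{z,2}\Psi$. Averaging gives $0\le T_4\le KM\Phi_2\Psi$.

By (4.2), $\sum_\alpha\|\Phi_\alpha\Psi\|^2\to\lambda_k\rho_0^{k+1}$ and $\|\Phi_1\Psi\|^2\to\lambda_{k+1}\rho_0^{k+1}$. The colours $2,\dots,q$ are interchangeable, and $\lambda_{k+1}/\lambda_k=(k+1)/(k+q)$. Hence $\|\Phi_2\Psi\|^2\to\lambda_k\rho_0^{k+1}/(k+q)$, and $\tau_4\le K^2M^2\rho_0/(k+q)$.

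Now let $k\to\infty$, then $\varepsilon\to0$, then $R\to\infty$, and finally $M\to\infty$. ∎

### 4.3 Marking condensed particles

For fixed $k$, we write $x\rightsquigarrow x_0$ if $\lim_{M\to\infty}\limsup_{R\to\infty}\limsup_{N\to\infty}|x-x_0|=0$.

**Lemma 4.2.** *We have*

$$
\operatorname{av}\|A_{z,1}^k\chi_zW-\Phi_1^kW\|^2\rightsquigarrow0,\qquad\operatorname{av}\|O_zW-\Phi_1^*\Phi_2W\|^2\rightsquigarrow0,\tag{4.3}
$$

*and*

$$
|B|^{-k}\langle\chi_z(n_z)_k\rangle\rightsquigarrow\rho_0^k,\qquad|B|^{-2k}\langle\chi_z(n_z)_k^2\rangle\rightsquigarrow\rho_0^{2k}.\tag{4.4}
$$

**Proof.** Let $A=A_{z,1}$ and $\chi^{(j)}=\mathbf 1\{\mathcal N_z\le M|B|-j\}$. Then $A\chi^{(j)}=\chi^{(j+1)}A$, and this operator has norm at most $\sqrt M$. Telescoping gives

$$
A^k\chi_zW-\chi^{(k)}\Phi_1^kW=\sum_{j=0}^{k-1}A^{k-j-1}\chi^{(j+1)}\Phi_1^j(A-\Phi_1)W .
$$

Now $\operatorname{av}\|(A_{z,\alpha}-\Phi_\alpha)W\|^2\le\langle D\rangle\to\delta(R)$. By Markov's inequality, $\operatorname{av}(1-\chi^{(k)})\le\rho|B|/(M|B|-k)$ pointwise. This proves the first claim in (4.3).

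The second follows in the same way from

$$
O_zW-\chi_z\Phi_1^*\Phi_2W=\chi_zA^*(A_{z,2}-\Phi_2)W+\chi_z(A-\Phi_1)^*\Phi_2W,
$$

since the commutator of $A-\Phi_1$ with its adjoint is a constant in $[0,|B|^{-1}]$.

The first claim in (4.4) follows from (4.1)–(4.3). For the second, apply the first with $2k$ in place of $k$, and use $|(n)_k^2-(n)_{2k}|\le C_kn^{2k-1}$ and $\chi_zn_z\le M|B|$. ∎

For an ordered $k$-tuple $I$ of distinct labels and $\sigma\in\mathfrak S_N$, define

$$
\mathbb M(I,\sigma)=\frac{q^{\operatorname{cyc}\sigma}}{N!\,Z_N|B|^{2k}}\operatorname{av}\int dX\,\chi_z(X)\,\mathbf 1\{x_I\in B_z^k\}\int_{B_z^k}du\;\mathcal K_\beta(X^{I\to u},X_\sigma).\tag{4.5}
$$

By (2.1), the total mass of $\mathbb M$ is $|\mathbb M|=|B|^{-k}\langle\chi_z(n_z)_k\rangle\rightsquigarrow\rho_0^k$. Let $\widehat{\mathbb M}=\mathbb M/|\mathbb M|$.

For $i\in I$, let $j\ge1$ be minimal with $\sigma^j(i)\in I$. Put $\sigma_I(i)=\sigma^j(i)$, and call $\{i,\sigma(i),\dots,\sigma^{j-1}(i)\}$ the *arc* of $i$. Cycles that avoid $I$ are called *free*. The arcs and the free cycles are the *pieces* of $(I,\sigma)$.

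**Lemma 4.3.** *Under $\widehat{\mathbb M}$, given $I$ and the pieces, $\sigma_I$ has the Ewens law with parameter $q$. Moreover,*

$$
\limsup_{M\to\infty}\limsup_{R\to\infty}\limsup_{N\to\infty}\ \widehat{\mathbb M}\Big[\sum_{\text{pieces }\kappa}\frac{|\kappa|^2}{|\Lambda|^2}\Big]\le q\,\epsilon_k .
$$

**Proof.** Let $\pi$ be a permutation supported on $I$. In (4.5), the substitution $X\mapsto X_\pi$ leaves $X^{I\to u}$ and the indicators unchanged, and turns $X_\sigma$ into $X_{\pi\sigma}$. So the integral takes the same value for $\sigma$ and $\pi\sigma$. These two permutations have the same pieces, and $(\pi\sigma)_I=\pi\sigma_I$. Finally, $\operatorname{cyc}\sigma=\operatorname{cyc}\sigma_I+\mathfrak f$, where $\mathfrak f$ is the number of free cycles. This proves the first claim.

For the second, expand $\operatorname{av}\|sA_{z,1}^k\chi_zW\|^2$ by (2.1). It is a sum over $I$, $\sigma$ and $j,j'\notin I$. The position factor is $|\Lambda|^{-2}q^{-\operatorname{cyc}\sigma}\mathbb M(I,\sigma)$. The colour operator is $E_{j'}^*E_j$ times the projection on colour 1 for all labels in $I$. All terms are non-negative, and we keep two kinds.

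- If $j\ne j'$ lie in the same free cycle, the colour sum is $q^{\mathfrak f-1}$.
- If $j$ precedes $j'$ in the same arc, the colour sum is $q^{\mathfrak f}\ge2q^{\mathfrak f-1}$. Here the stretch $\sigma(j),\dots,j'$ has colour 2, and the rest of the marked cycles has colour 1.

Each piece $\kappa$ therefore contributes at least $q^{\mathfrak f-1}(|\kappa|^2-3|\kappa|)$. Under the Ewens law, $q^{-\operatorname{cyc}\sigma_I}$ has mean $k!/(q(q+1)\cdots(q+k-1))=\lambda_k$. Hence

$$
\operatorname{av}\|sA_{z,1}^k\chi_zW\|^2\ge\frac{\lambda_k|\mathbb M|}q\Big(\widehat{\mathbb M}\Big[\sum_\kappa\frac{|\kappa|^2}{|\Lambda|^2}\Big]-\frac{3N}{|\Lambda|^2}\Big).
$$

Conclude by (4.3), the bound $\|s\|\le\rho$, and $|\mathbb M|\rightsquigarrow\rho_0^k$. ∎

**Lemma 4.4.** *We have $\sum_\sigma\big|\sum_I\widehat{\mathbb M}(I,\sigma)-\mathbb P_N(\sigma)\big|\rightsquigarrow0$.*

**Proof.** Fix $M,R,\varepsilon$, and use the notation of the proof of Proposition 2.2 for $k$ particles. Define functions of the paths on $[0,\beta/2]$ by

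$$
w_z^I=\mathbf 1_{G_z^I}\,\frac1{|B|^k}\int_{B_z^k}\frac{\zeta_z^I(u)}{\zeta_z^I(x_I)}\,du,\qquad w_z=\frac{\chi_z}{|B|^k}\sum_Iw_z^I,\qquad\overline w=\operatorname{av}w_z .
$$

By (2.4), $w_z\le M^kK$.

*First moment.* Integration over the paths in $I$ gives

$$
\int w_z^I\,d\mathfrak m_{X,Y}=\mathbf 1\{x_I\in B_z^k\}\,\frac1{|B|^k}\int_{B_z^k}\mathfrak m_{X^{I\to u},Y}(G_z^I)\,du .
$$

The integrand lies between $\mathfrak m_{X^{I\to u},Y}(G_z)$ and $\mathcal K_{\beta/2}(X^{I\to u},Y)$. Attaching the second halves of the paths, we get

$$
\mathbb E_N[\overline w;\sigma]\le\sum_I\mathbb M(I,\sigma),\qquad|\mathbb M|-\mathbb E_N\overline w\le\operatorname{av}\frac{(W,\chi_z(n_z)_kW_z^{\rm b})}{|B|^k}\le M^k\varepsilon.\tag{4.6}
$$

*Second moment.* Let $L$ be the side length of $\Lambda$. Since $w_z$ is bounded, pairs with $\operatorname{dist}(z,z')\le\sqrt L$ contribute $o(1)$ to $\mathbb E_N\overline w^2$.

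For the other pairs, only disjoint tuples $I,I'$ occur. By (V), the interaction between $k$ paths confined near $z$ and $k$ paths confined near $z'$ is $o(1)$, uniformly. Let $\zeta(u,u')$ be the joint analogue of $\zeta^I_z(u)$ for both groups of paths. Deleting the interaction between the groups changes each of $\zeta^I_z$, $\zeta^{I'}_{z'}$ and $\zeta$ by a factor $e^{o(1)}$, and makes $\zeta$ the product of the other two. Hence

$$
w_z^Iw_{z'}^{I'}\le e^{o(1)}\,\mathbf 1_{G_z^I\cap G_{z'}^{I'}}\,\frac1{|B|^{2k}}\int_{B_z^k}\int_{B_{z'}^k}\frac{\zeta(u,u')}{\zeta(x_I,x_{I'})}\,du'\,du .
$$

Drop the constraints on $h^I_z$ and $h^{I'}_{z'}$ from the indicator, and integrate over both groups as before. By the Cauchy–Schwarz inequality and translation invariance,

$$
\mathbb E_N[w_zw_{z'}]\le e^{o(1)}\frac{\langle\chi_z(n_z)_k\,\chi_{z'}(n_{z'})_k\rangle}{|B|^{2k}}\le e^{o(1)}\frac{\langle\chi_z(n_z)_k^2\rangle}{|B|^{2k}}.
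$$

*Conclusion.* By (4.6), the sum $\sum_\sigma|\sum_I\mathbb M(I,\sigma)-\rho_0^k\mathbb P_N(\sigma)|$ is at most $M^k\varepsilon+\mathbb E_N|\overline w-\rho_0^k|$. By the two moment bounds, this is at most

$$
M^k\varepsilon+\Big(\frac{\langle\chi_z(n_z)_k^2\rangle}{|B|^{2k}}-2\rho_0^k(|\mathbb M|-M^k\varepsilon)+\rho_0^{2k}+o(1)\Big)^{1/2}.
$$

The measure $\mathbb M$ does not depend on $\varepsilon$. Let $N\to\infty$, then $\varepsilon\to0$, and apply (4.4). ∎

### 4.4 Identification of the limit

Under $\widehat{\mathbb M}$, let $m_1,\dots,m_k$ be the lengths of the arcs divided by $|\Lambda|$, and let $m=\sum_im_i$. By Lemma 4.3 and (A1), the partition of the arcs into cycles can be sampled as follows. Take $\mathfrak p\sim\mathrm{PD}(q)$ independent of the pieces, and put each arc independently into class $j$ with probability $\mathfrak p_j$.

Given the pieces and $\mathfrak p$, the mass of class $j$ has mean $m\mathfrak p_j$ and variance at most $\mathfrak p_j\sum_im_i^2$. We match the free cycles with zeros. Since decreasing rearrangement contracts $\|\cdot\|_2$, this coupling satisfies

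$$
\mathbb E\,\|\boldsymbol\ell^N-m\mathfrak p\|_2^2\le\widehat{\mathbb M}\Big[\sum_\kappa\frac{|\kappa|^2}{|\Lambda|^2}\Big].
$$

The laws of $m\mathfrak p$, with $m\in[0,\rho]$ independent of $\mathfrak p$, form a weakly compact set $\mathcal L$. By Lemmas 4.3 and 4.4, the bounded-Lipschitz distance from the $\mathbb P_N$-law of $\boldsymbol\ell^N$ to $\mathcal L$ has limit superior at most $(q\epsilon_k)^{1/2}$, for every $k$. By Proposition 4.1, every limit law belongs to $\mathcal L$.

It remains to prove that $m>0$ almost surely. Pass to a subsequence along which $\boldsymbol\ell^N$ converges in distribution to $m\mathfrak p$. For $t>0$, let

$$
\theta_t=\mathbf 1\{|N^1_\Lambda-N/q|\le t|\Lambda|\}.
$$

Chebyshev's inequality for the colouring of the cycles gives $\langle\theta_t\rangle\ge\mathbb E_N(1-\|\boldsymbol\ell^N\|_2^2/t^2)_+$. So $\liminf_N\langle\theta_t\rangle\ge\mathbb P(m=0)$ for every $t$, and it suffices to show

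$$
\lim_{t\downarrow0}\limsup_{N\to\infty}\langle\theta_t\rangle=0.\tag{4.7}
$$

In the expansion (2.1) of $\|s\theta_tW\|^2$, the colours on one cycle are prescribed and the other cycles are coloured independently. Let $J_t$ be the number of entries of $\boldsymbol\ell^N$ that exceed $2t$. By (A2),

$$
\|s\theta_tW\|^2\le C\,\mathbb E_N\big[\|\boldsymbol\ell^N\|_2^2\,(1+J_t)^{-1/2}\big].
$$

The integrand is bounded and upper semicontinuous on $\mathcal S$. At $m\mathfrak p$ it tends to zero as $t\downarrow0$, because either $m=0$ or $J_t\to\infty$. Hence

$$
\lim_{t\downarrow0}\limsup_{N\to\infty}\|s\theta_tW\|=0.\tag{4.8}
$$

By Lemma 3.2 and (4.3), for every $\varepsilon>0$ there is $K$ such that

$$
0\le\Phi_1^*\Phi_2W\le KsW+F_N,\qquad\limsup_N\|F_N\|\le\varepsilon .
$$

Both $\Phi_1^*\Phi_2$ and $s$ raise $N_\Lambda^1$ by one. Restricting the inequality to the corresponding values of $N^1_\Lambda$ gives $\|\Phi_1^*\Phi_2\theta_tW\|\le K\|s\theta_tW\|+\|F_N\|$. Let $\widehat N_{0,\alpha}$ be the number of particles of momentum zero and colour $\alpha$. Since $\varepsilon$ is arbitrary, (4.8) yields

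$$
\lim_{t\downarrow0}\limsup_{N\to\infty}\frac{\langle\theta_t\widehat N_{0,1}\widehat N_{0,2}\rangle}{|\Lambda|^2}=0.\tag{4.9}
$$

The three observables in (4.9) commute. The symmetric powers of $\mathbb C^q$ are irreducible under $U(q)$. So, given $\widehat N_0=n$, the vector $(\widehat N_{0,\alpha})_\alpha$ is uniform on the non-negative integer vectors with sum $n$. By (1.4), $\widehat N_{0,1}\widehat N_{0,2}/|\Lambda|^2$ therefore converges in distribution to an almost surely positive variable. Thus (4.9) implies (4.7), and Theorem 1.2(ii) is proved. ∎

## 5. Appendix: two facts from probability

Let $U_1,U_2,\dots$ be independent with density $q(1-u)^{q-1}$ on $[0,1]$. The law $\mathrm{PD}(q)$ is that of the decreasing rearrangement of the numbers $U_j\prod_{i<j}(1-U_i)$. They are almost surely positive and sum to one. The Ewens law with parameter $q$ gives $\pi\in\mathfrak S_k$ the probability $q^{\operatorname{cyc}\pi}/(q(q+1)\cdots(q+k-1))$.

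**(A1) Kingman's representation** [Pi06, Chapters 2–3]. Let $\mathfrak p\sim\mathrm{PD}(q)$. Given $\mathfrak p$, let $\xi_1,\dots,\xi_k$ be independent with law $\mathfrak p$. Then the partition of $\{1,\dots,k\}$ by equal values of $\xi$ has the law of the cycle partition of an Ewens permutation with parameter $q$.

**(A2) The Kolmogorov–Rogozin inequality** [Pe95, Chapter 2]. For a real random variable $\xi$ and $a>0$, let $\mathcal Q(\xi)=\sup_x\mathbb P(x\le\xi\le x+a)$. There is an absolute constant $C$ such that, for independent $\xi_i$,

$$
\mathcal Q\Big(\sum_i\xi_i\Big)\le C\Big(\sum_i(1-\mathcal Q(\xi_i))\Big)^{-1/2}.
$$
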